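# Quantum $q$-Langlands Correspondence for All Simple Lie Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aganagic, Frenkel and Okounkov identified the $q$-conformal blocks of $\mathcal W_{q,t}(\mathfrak g)$ with solutions of qKZ equations for simply-laced $\mathfrak g$, and conjectured the same for all simple $\mathfrak g$. We show that the conjecture fails as stated in every other type, and we prove a corrected form. The magnetic side is unchanged. The electric side becomes the qKZ system of the simply-laced algebra that folds to ${}^L\mathfrak g$, twisted by the diagram automorphism. This supplies the folded qKZ system sought by Frenkel, Hernandez and Reshetikhin. We also show that the ordinary qKZ system of ${}^L\mathfrak g$ corresponds to the electric blocks of the deformed $\mathcal W$-algebra of ${}^L\mathfrak g$.

## 1 Introduction

### 1.1 Overview

One aspect of the quantum geometric Langlands correspondence is a match between conformal blocks of the affine algebra of ${}^L\mathfrak g$ and of the $\mathcal W$-algebra of $\mathfrak g$. Aganagic, Frenkel and Okounkov [AFO] proposed a $q$-deformation of this match on the cylinder. Its electric side consists of solutions of the quantum Knizhnik–Zamolodchikov (qKZ) equations [IFR] for $U_\hbar(\widehat{{}^L\mathfrak g})$. Its magnetic side consists of screened correlators of the algebra $\mathcal W_{q,t}(\mathfrak g)$ of [FR]. For $t=q^m/\hbar$, where $m$ is the lacing number, the proposal is
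$$\text{covector}\times\text{qKZ solution}=\mathcal W_{q,t}(\mathfrak g)\text{-block},\tag{1.1}$$
with a covector rational in the parameters. Theorem 1 of [AFO] proves this for simply-laced $\mathfrak g$, using the quantum K-theory of Nakajima varieties. The remaining types are the conjecture of [AFO, §1.6].

**1.1.1.** In the simply-laced case, descendant insertions are treated in [Sm, AO]. For the other types, Frenkel, Hernandez and Reshetikhin [FHR] observed that the limit $q\to1$ of the magnetic side leads to *folded* Bethe equations (see also [CK]). These differ from the Bethe equations of the quantum affine algebra. They argued that another system must replace qKZ in (1.1), and posed its existence as an open question. We know of no later construction.

The undeformed categorical conjecture of [AFO] was recently proved at irrational levels by Arakawa and Li [AL]; see also [CDN]. Those results do not address the $q$-deformation.

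**1.1.2.** We construct the missing system and prove (1.1) for every simple $\mathfrak g$. The foldings considered in [AFO] and [FHR] start from the simply-laced algebra that folds to $\mathfrak g$. We start from the one that folds to ${}^L\mathfrak g$. Its automorphism enters as a twist of the equations, and we do not pass to invariants.

### 1.2 Statement of the correspondence

Let $\tilde{\mathfrak g}$ be simply-laced, with a diagram automorphism $\sigma$ of order $m$ such that $\tilde{\mathfrak g}^\sigma={}^L\mathfrak g$:

| $\mathfrak g$ | $ADE$ | $B_r$ | $C_r$ | $F_4$ | $G_2$ |
|---|---|---|---|---|---|
| $\tilde{\mathfrak g}$ | $\mathfrak g$ | $A_{2r-1}$ | $D_{r+1}$ | $E_6$ | $D_4$ |
| $m$ | 1 | 2 | 2 | 2 | 3 |

The $\sigma$-orbits of nodes, which we call *types*, are the nodes of $\mathfrak g$. Fix marked points $a_1,\dots,a_n$ of types $i_\ell$, and a non-negative integer $d_i$ for each type.

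**1.2.1.** On the *electric* side, let $V$ be the tensor product of the fundamental $U_\hbar(\widehat{\tilde{\mathfrak g}})$-modules attached to the marked points. Let $V_d\subset V$ be the subspace of ${}^L\mathfrak g$-weight $\sum_\ell{}^Lw_{i_\ell}-\sum_i d_i\,{}^Le_i$, where ${}^Lw_i$ are the fundamental weights and ${}^Le_i$ the simple roots. The *folded qKZ system* is the qKZ system on $V_d$ with its Cartan twist $z$ replaced by $z\sigma$; see (2.4).

**1.2.2.** On the *magnetic* side we take the blocks of [AFO],
$$\mathcal V_f=\langle\mu'|\prod_\ell V^\vee_{i_\ell}(a_\ell)\prod_i(Q_i^\vee)^{d_i}|\mu\rangle_f .$$
The subscript indicates that a symmetric Laurent polynomial $f$ in the screening variables is inserted in the integral. This accounts for descendants of the two external states. The primary block is $f=1$. By a *block* we mean the family $(\mathcal V_f)$ given by one contour.

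**1.2.3.** Our main result is the following.

**Theorem 1.** *Let $\mathfrak g$ be any simple Lie algebra, let $N\in\mathbb Z$, and let $t=q^{Nm}/\hbar$, with generic parameters. There are covectors $C_f\in V_d^*$, rational in $q,\hbar^{1/2},a,z$, such that*
$$\mathcal V_f=\langle C_f,\Psi\rangle\tag{1.2}$$
*defines an isomorphism from the space of solutions $\Psi$ of the folded qKZ system onto the space of $\mathcal W_{q,t}(\mathfrak g)$-blocks. Both spaces have dimension $\dim V_d$.*

The normalization of $a$ and the relation between $z$ and $\mu$ are given in Lemma 3.3. The case $m=N=1$, $f=1$ is the relation (1.1) proved in [AFO]. The second theorem shows that the change of electric side is necessary, and identifies what the original electric side computes.

**Theorem 2.** *(a) If $\mathfrak g$ is not simply-laced, then (1.1) is false for the qKZ system of $U_\hbar(\widehat{{}^L\mathfrak g})$.*

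*(b) For every simple $\mathfrak g$ and every $N\in\mathbb Z$, the conclusion of Theorem 1 holds for that system if the magnetic blocks of $\mathcal W_{q,t}(\mathfrak g)$ are replaced by the electric blocks of $\mathcal W_{\tau,q}({}^L\mathfrak g)$, where $\tau=q^N\hbar^{-1/m}$.*

In (b), $V_d$ is formed from fundamental $U_\hbar(\widehat{{}^L\mathfrak g})$-modules, and the covectors are rational in $\hbar^{1/2m}$.

### 1.3 Key points of the proof

We compare integrands modulo total $q$-differences, in the spirit of Aomoto [Ao]. The rational multiples of the qKZ master function form a module over the ring of difference operators in the integration variables. This module has a smallest nonzero submodule $M$, analogous to the intermediate extensions used in [BFS].

An elementary criterion shows that $M$ contains both the $\mathcal W$-algebra integrand and the weight functions. We then prove that the weight functions form a basis of the symmetric part of $M$ modulo total differences. The covector $C_f$ lists the coordinates of the $\mathcal W$-algebra integrand in this basis.

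Several tools are known. Weight functions for all types were constructed in [EKP]. Our derivation of the qKZ equations follows the method of [Re, TV]. The residue formula (5.3) is of the kind used in [Ne]. Twists by diagram automorphisms occur for traces of intertwiners in [ES].

We do not construct folded elliptic stable envelopes, so we have no closed formula for the contour that gives a prescribed solution. We also do not realize the folded solutions as correlators of intertwiners.

### 1.4 Plan of the paper

Section 2 defines the two sides. Section 3 constructs $M$, and Section 4 derives the folded qKZ equations. Section 5 proves Theorems 1 and 2(b). Section 6 proves Theorem 2(a), and Section 7 discusses the critical and conformal limits.

## 2 $q$-deformed conformal blocks

We treat two cases together. Each is a simple Lie algebra $\mathfrak a$ with a diagram automorphism $\sigma$ and parameters $v,\tau$:

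- **(F)** $\mathfrak a=\tilde{\mathfrak g}$ with $\sigma$ as above, $\hbar=v^{-2}$, and $\tau=t=q^{Nm}v^2$;
- **(S)** $\mathfrak a={}^L\mathfrak g$ with $\sigma=1$, $\hbar=v^{-2m}$, and $\tau=q^Nv^2$.

We take $|q|<1$. *Generic* means that $q,v,a_\ell,z_i$ are algebraically independent. We work over $K=\mathbb Q(q,v,a,z)\subset\mathbb C$, and write $\varphi_q(u)=\prod_{r\ge0}(1-q^ru)$.

### 2.1 Electric side

**2.1.1.** We call the nodes of $\mathfrak a$ *colors*. Let $(b_{jj'})$ be the symmetrized Cartan matrix, with $b_{jj}=2$ for short roots, and put $v_j=v^{b_{jj}/2}$. Let $m_i$ be the number of colors of type $i$, and put $q_i=q^{m_i}$. In case (F), $m_i=m$ for long nodes of $\mathfrak g$ and $m_i=1$ for short ones.

Two colors of the same type are never adjacent. We choose a *base color* of each type so that adjacent types have adjacent base colors.

A *particle* is a pair $p=(j,x)$, where $j$ is a color and $x\in\mathbb C^\times$. Its shift is
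$$Sp=(\sigma j,qx).$$
For $p'=(j',x')$ put $b=b(p,p')=b_{jj'}$ and
$$\zeta(p,p')=\frac{x-v^{-b}x'}{x-x'},\qquad s(p,p')=\frac{\zeta(p',p)}{\zeta(p,p')}=\frac{x-v^bx'}{v^bx-x'}.\tag{2.1}$$
A *marked point* is a pair $P=(j',a)$, shifted in the same way. We set $b(p,P)=-\delta_{jj'}b_{jj}/2$ and define $s(p,P)$ by the last expression in (2.1). Both $\zeta$ and $s$ are invariant under a simultaneous shift of their arguments.

**2.1.2.** Let $U$ be the quantum loop algebra of $\mathfrak a$ with parameter $v$, in the conventions of [Be, FH]. It has Drinfeld currents $e_j(x)=\sum_r e_{j,r}x^{-r}$, $f_j(x)$ and $\psi_j^\pm(x)$, with $\psi^\pm_j$ expanded at $x=\infty$ and $x=0$ respectively. Among the relations are
$$[e_{j,r},f_{j'}(x)]=\delta_{jj'}\,x^r\,\frac{\psi^+_j(x)-\psi^-_j(x)}{v_j-v_j^{-1}},\qquad e_{j'}(x')\psi_j^\pm(x)=s(p,p')\,\psi^\pm_j(x)e_{j'}(x').\tag{2.2}$$
On the affine Chevalley generators, $\Delta(e_j)=e_j\otimes1+K_j\otimes e_j$. With this coproduct, our $\hbar$ agrees with the one in the integral solutions of [AFO, §5.1].

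Composing $\sigma$ with a loop rotation gives a Hopf automorphism $\varpi$ with $\varpi(e_{j,r})=q^{-r}e_{\sigma j,r}$.

**2.1.3.** Let $V(P)$ be the fundamental module on whose highest vector $|0\rangle$ the currents $\psi_j^\pm(x)$ act by $s(p,P)$. There is a linear isomorphism
$$\sigma:V(P)\to V(SP),\qquad u|0\rangle\mapsto\varpi(u)|0\rangle\quad(u\in U).\tag{2.3}$$

For marked points $P_\ell=(j_\ell,a_\ell)$, the module $V=V(P_1)\otimes\dots\otimes V(P_n)$ is simple, since no ratio $a_\ell/a_{\ell'}$ is a power of $v$ [FM]. Its highest vector has eigenvalues $\psi(p)=\prod_\ell s(p,P_\ell)$. Let $R_{\ell\ell'}$ be the isomorphism $V(P_\ell)\otimes V(P_{\ell'})\to V(P_{\ell'})\otimes V(P_\ell)$ preserving highest vectors, followed by the flip. It is rational in $a_\ell/a_{\ell'}$.

A weight vector has *depth* $d$ if its weight is the highest weight minus a sum of simple roots, of which $d_i$ have type $i$. These vectors span $V_d$, on which we let $z$ act by $\prod z_i^{d_i}$. Let $T_\ell$ replace $P_\ell$ by $SP_\ell$. The folded qKZ system is
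$$\Psi(T_\ell P)=R_{\ell,\ell-1}\Big(\frac{qa_\ell}{a_{\ell-1}}\Big)\cdots R_{\ell1}\Big(\frac{qa_\ell}{a_1}\Big)\;(z\sigma)_\ell\;R_{\ell n}\Big(\frac{a_\ell}{a_n}\Big)\cdots R_{\ell,\ell+1}\Big(\frac{a_\ell}{a_{\ell+1}}\Big)\Psi(P).\tag{2.4}$$
For $\sigma=1$ it is the usual qKZ system. At a long node of $\mathfrak g$, the $m$-th iterate of (2.4) is a $q^m$-difference equation in a fixed space.

We regard a solution as a function on the orbit of $P$ under the $T_\ell$. All operators in (2.4) are invertible, so a solution is determined by its value at $P$.

### 2.2 Magnetic side

**2.2.1.** Take $k=\sum d_i$ variables $x_\alpha$ of types $i_\alpha$, numbered so that equal types are consecutive. Give all variables and marked points their base colors. For each pair of them, let $b$ be the pairing of their colors and $m'$ the smaller of their orbit sizes, and put $q'=q^{m'}$. Define
$$I=\prod_\alpha x_\alpha^{\mu_{i_\alpha}}\prod_{\substack{\alpha\ne\beta\\ i_\alpha=i_\beta}}\frac{\varphi_{q'}(x_\alpha/x_\beta)}{\varphi_{q'}(\tau^{b/2}x_\alpha/x_\beta)}\prod_{\substack{\alpha<\beta\\ i_\alpha\ne i_\beta}}\Gamma(x_\alpha/x_\beta)\prod_{\alpha,\ell}\Gamma(x_\alpha/a_\ell),\tag{2.5}$$
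where
$$\Gamma(u)=\frac{\varphi_{q'}(q'^{1/2}\tau^{-b/2}u)}{\varphi_{q'}(q'^{1/2}\tau^{b/2}u)}.$$

In case (F), $I$ is the integrand of the magnetic blocks of $\mathcal W_{q,t}(\mathfrak g)$ given in [AFO, §2.2]. As in [AFO, §3.5], factors independent of $x$ are omitted, and the theta ratios and zero modes that come from operator ordering are absorbed into $\mu$ and the contour.

In case (S), $I$ is the integrand of the electric blocks of $\mathcal W_{\tau,q}({}^L\mathfrak g)$, in the same sense. Indeed, the commutation relations in [AFO, §2.2] give the contraction $(1-u)\varphi_q(q\tau^{-b/2}u)/\varphi_q(\tau^{b/2}u)$ for two electric screening currents at the same node. They give $\Gamma(u)$ for currents at different nodes, and for a current and a vertex operator.

**2.2.2.** Following [AFO, §2.2], we take integration to mean any shift-invariant linear functional. Let $M_I$ be the span of all shifts of Laurent polynomial multiples of $I$ under $x_\alpha\mapsto q_{i_\alpha}x_\alpha$. A *contour* is a shift-invariant linear functional $\int$ on $M_I$. Its values may lie in any fixed field containing $K$, such as $\mathbb C$ or a field of formal series in $z$.

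We will see that $M_I$ does not change under $a_\ell\mapsto q_{i_\ell}a_\ell$. A contour therefore defines a block $\mathcal V_f(a)=\int fI$ on the whole lattice of shifts of $a$. Here $f$ is symmetric in the variables of each type.

## 3 The minimal module

### 3.1 The master function

Let $X$ be the set of tuples $(p_1,\dots,p_k)$ of particles of types $i_1,\dots,i_k$. It is a union of tori, one for each coloring. Let $X_0$ be the torus of the base coloring. We write $S_\alpha$ for the shift of $p_\alpha$, and $S_B=\prod_{\alpha\in B}S_\alpha$.

Let $p'$ be a particle or a marked point. Put $u=x/x'$ and $b_r=b(S^rp,p')$, and define
$$G(p,p')=\gamma(p,p')\prod_{r\ge1}\frac{1-v^{-b_r}q^ru}{1-v^{b_r}q^ru}.$$
Here $\gamma=c\,u^\nu$, where $c$ depends on the colors and $\nu$ only on the types. We require $\gamma(Sp,Sp')=\gamma(p,p')$ and $\gamma(p,Sp')=v^{b_0}\gamma(p,p')$.

Such a $\gamma$ exists. Up to a simultaneous shift, the pairs of colors form one cycle of length $m'$. Going once around the cycle fixes $\nu$, and the constants are then determined by setting $c=1$ on base colors. We obtain
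$$G(Sp,Sp')=G(p,p'),\qquad G(p,Sp')=s(p,p')G(p,p').\tag{3.1}$$

With $q^{\eta_i}=z_i$, set
$$\Phi=\prod_\alpha x_\alpha^{\eta_{i_\alpha}}\prod_{\alpha<\beta}G(p_\alpha,p_\beta)\prod_{\alpha,\ell}G(p_\alpha,P_\ell),\qquad\Omega=\Phi\Big/\prod_{\alpha<\beta}\zeta(p_\alpha,p_\beta).$$
For a splitting $\{1,\dots,k\}=A\sqcup B$, write
$$\zeta(A,B)=\prod_{\alpha\in A,\,\beta\in B}\zeta(p_\alpha,p_\beta),\qquad\psi(B)=\prod_{\beta\in B}\psi(p_\beta),\qquad z^B=\prod_{\beta\in B}z_{i_\beta}.$$
Applying (3.1) to each pair gives
$$S_B\big(\Omega\,\zeta(A,B)\,\psi(B)\big)=z^B\,\Omega\,\zeta(B,A),\qquad T_\ell\Omega=\Omega\prod_\alpha s(p_\alpha,P_\ell).\tag{3.2}$$
In particular,
$$\frac{S_\alpha\Omega}{\Omega}=\frac{z_{i_\alpha}}{\psi(Sp_\alpha)}\prod_{\beta\ne\alpha}\frac{\zeta(p_\alpha,p_\beta)}{\zeta(p_\beta,Sp_\alpha)}.\tag{3.3}$$

Let $\mathcal O$ be the ring of functions on $X$ that are Laurent polynomials over $K$ on each torus. Let $\mathcal D$ be generated by $\mathcal O$ and the $S_\alpha^{\pm1}$, and let $\mathcal L$ be the $\mathcal D$-module of rational multiples of $\Omega$.

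The module $\mathcal L$ is determined by (3.3), so it does not depend on the numbering of the particles. Permutations of particles of equal type act on it through the rational coefficient, and they normalize $\mathcal D$. By (3.2), $\mathcal L$ does not change under $T_\ell$.

### 3.2 A membership criterion

Fix one torus of $X$. Write $h\approx h'$ if each shift preserving this torus multiplies $h/h'$ by a constant times a Laurent monomial. For example, $\varphi_{q'}(u)\varphi_{q'}(q'/u)\approx1$.

Consider an oriented graph on $\{0,1,\dots,k\}$, and put $x_0=1$. Attach to each arrow $e:\alpha\to\beta$ a monomial $w_e=c_ex_\alpha/x_\beta$ and a positive power $q_e$ of $q$. We assume that shifts preserving the torus multiply $w_e$ by integer powers of $q_e$.

**Lemma 3.1.** *Let $h\in\mathcal L$ be supported on this torus, with $h\approx f\prod_e\varphi_{q_e}(w_e)^{-1}$ for some $f\in\mathcal O$. Suppose that no simple oriented cycle has $\prod c_e\in q^{\mathbb Z_{\le0}}$. Then $h$ lies in every nonzero submodule of $\mathcal L$.*

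*Proof.* We may assume $f=1$. A nonzero submodule contains $\rho h$ for some nonzero Laurent polynomial $\rho$. The Laurent polynomials $g$ for which $gh$ lies in the submodule form an ideal. By the Nullstellensatz, it suffices to find for each point $y$ of the torus such a $g$ with $g(y)\ne0$.

Call $e$ *singular* if $w_e(y)\in q^{\mathbb Z_{\le0}}$. By hypothesis, the singular arrows contain no oriented cycle. Consider the shifts $x\mapsto q^\lambda x$ preserving the torus, with $\lambda_0=0$, such that $\lambda_\alpha\le\lambda_\beta$ for every singular arrow $\alpha\to\beta$. They are the lattice points of a cone with nonempty interior. The points $q^\lambda y$ are therefore Zariski dense, and we can choose $\lambda$ with $\rho(q^\lambda y)\neq0$. Up to a monomial,
$$\frac{h}{S^\lambda(\rho h)}=\frac1{\rho(q^\lambda x)}\prod_{e:\alpha\to\beta}\frac{\varphi_{q_e}(q^{\lambda_\alpha-\lambda_\beta}w_e)}{\varphi_{q_e}(w_e)}.$$
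A factor with $\lambda_\alpha\le\lambda_\beta$ is a Laurent polynomial. Any other factor is the reciprocal of a product of terms $1-q^rw_e$ with $r\ge0$. These do not vanish at $y$, because $e$ is not singular. The denominator of the right side is the required $g$. $\square$

Let $M$ be the intersection of all nonzero submodules of $\mathcal L$. For a total order $\prec$ on the set of all particles and marked points, put
$$\Phi_\prec=\Omega\prod_{\alpha\prec\beta}\zeta(p_\alpha,p_\beta)\prod_{\ell\prec\alpha}s(p_\alpha,P_\ell).$$
The *standard order* lists $p_1,\dots,p_k$ and then the marked points. It gives $\Phi_\prec=\Phi$.

**Lemma 3.2.** *Every $\Phi_\prec$ lies in $M$.*

*Proof.* We work on one torus at a time. A pair $(p,p')$, taken in the standard order, contributes $G$ to $\Phi_\prec$ if $p\prec p'$, and $Gs$ otherwise. Since $b_r$ has period $m'$,
$$G\approx\prod_{r=1}^{m'}\frac1{\varphi_{q'}(v^{b_r}q^ru)\,\varphi_{q'}(v^{b_r}q^{m'-r}u^{-1})}.$$
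The same formula holds for $Gs$ with $r=0,\dots,m'-1$. So every arrow carries a non-negative power of $q$, and every arrow that ascends for $\prec$ carries a positive one.

Now merge all marked points into the vertex $0$. A simple cycle that enters and leaves $0$ through different marked points has $\prod c_e$ depending on $a_\ell/a_{\ell'}$. Every other simple cycle contains an ascending arrow, so $\prod c_e\in v^{\mathbb Z}q^{\mathbb Z_{>0}}$. In both cases Lemma 3.1 applies. $\square$

Thus $M\ne0$, and any nonzero element generates $M$. Being canonical, $M$ is stable under permutations and does not change under $T_\ell$. We put $\nabla M=\sum_\alpha(S_\alpha-1)M$, and write $\equiv$ for equality modulo $\nabla M$.

### 3.3 The $\mathcal W$-algebra integrand

The Dynkin diagram is a tree. We can therefore rescale the $x_\alpha$ and $a_\ell$, by constants depending only on their types, so that each $\Gamma(u)$ in (2.5) becomes
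$$\varphi_{q'}(\tau^{-b}v^bu)/\varphi_{q'}(v^bu).\tag{3.4}$$
We use these variables from now on.

**Lemma 3.3.** *There are constants $c_i,c_\ell$, independent of $\mu$ and $a$, such that for $z_i=q^{\mu_i+c_i}$ we have on $X_0$*
$$I\cdot\prod_\ell a_\ell^{-c_\ell}=\vartheta\,\rho\,\Omega.$$
*Here $\vartheta$ is shift-invariant and independent of $a$, and $\rho$ is a symmetric rational function independent of $z$. Extended by zero to $X$, the function $\rho\Omega$ lies in $M$.*

*Proof.* Note that $\tau/v^2$ is an integer power of every $q'$.

Consider first two particles of different types, or a particle and a marked point. On base colors, $b_r=b$ if $m'$ divides $r$, and $b_r=0$ otherwise. Hence
$$G=u^\nu\,\varphi_{q'}(q'v^{-b}u)/\varphi_{q'}(q'v^bu).$$
So (3.4) is a rational multiple of $u^{-\nu}G$. The powers $u^{-\nu}$ combine into $\prod x_\alpha^{c_{i_\alpha}}\prod a_\ell^{c_\ell}$, which defines the constants.

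Consider next two particles of the same type. Replacing $\tau$ by $v^2$ changes their factor in (2.5) by a symmetric rational function. After this replacement, the shift $u\mapsto q'u$ multiplies the factor by
$$\frac{(1-v^bu)(1-q'u)}{(1-u)(v^b-q'u)}=\frac{\zeta(p,p')}{\zeta(p',S^{m'}p)}.$$
By (3.1), it multiplies $G/\zeta$ by the same function. The ratio of the two factors is thus periodic, and these ratios make up $\vartheta$.

It remains to apply Lemma 3.1. Rescaling does not affect its hypothesis, so we use the form (2.5). We have
$$\varphi_{q'}(u)\varphi_{q'}(u^{-1})\approx1-u,\qquad\Gamma(u)\approx\frac1{\varphi_{q'}(q'^{1/2}\tau^{b/2}u)\,\varphi_{q'}(q'^{1/2}\tau^{b/2}u^{-1})}.$$
There are two kinds of arrows. Those between equal types carry a positive power of $\tau$. Those coming from $\Gamma$ carry $q'^{1/2}\tau^{b/2}$ with $b<0$.

If the product around a cycle is a power of $q$, then it involves no ratio $a_\ell/a_{\ell'}$ and its total power of $\tau$ is zero. The cycle then contains an arrow of the second kind, so the power of $q$ is positive. $\square$

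We include the factor $\prod a_\ell^{-c_\ell}$ in the normalization of the blocks. Since $\rho\Omega$ generates $M$, the lemma identifies $M_I$ with the part of $M$ supported on $X_0$. The shifts permute the tori of $X$ transitively. Hence **contours are the same as linear functionals on $M/\nabla M$.**

## 4 Weight functions and qKZ

### 4.1 Weight functions

**4.1.1.** Let $\mathcal A\subset U$ be generated by all $e_{j,r}$, and $\mathcal A^+$ by those with $r\ge0$. Let $\mathcal A^+_>$ be the part of $\mathcal A^+$ of nonzero weight. Symmetric functions of particles form an algebra under the shuffle product
$$F_1*F_2=\sum_{A\sqcup B}F_1(A)F_2(B)\,\zeta(A,B).$$
There is a homomorphism from $\mathcal A$ to this algebra, which sends $e_{j,r}$ to the function equal to $x^r$ on color $j$ and to zero on other colors [En, NT]. We use the same letter for an element and its image. Then $(\varpi F)(Sp)=F(p)$. We write $\psi F$ for $F$ multiplied by $\prod_\alpha\psi(p_\alpha)$.

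**4.1.2.** We use the following facts about the universal $R$-matrix $\mathcal R$; see [Da] and [FH, §7].

It satisfies $\mathcal R\Delta=\Delta^{\rm op}\mathcal R$ and $(1\otimes\Delta)\mathcal R=\mathcal R_{13}\mathcal R_{12}$, and it is fixed by $\varpi\otimes\varpi$. It factors as $\mathcal R^+\mathcal R^0\mathcal R^-\mathcal R^\infty$, where $\mathcal R^0$ and $\mathcal R^\infty$ involve only Cartan generators. The first leg of $\mathcal R^+$ lies in $\mathcal A^+$, and the second leg of $\mathcal R^-$ lies in $\mathcal A$. Both $\mathcal R^\pm$ equal $1$ plus terms whose legs have nonzero opposite weights.

For a simple finite-dimensional module $V$, it follows that
$$\mathcal R(1\otimes|0\rangle)=E_V\,k_V,\qquad E_V=\mathcal R^+(1\otimes|0\rangle),$$
where $k_V$ is a Cartan element. The explicit formula for $\mathcal R^0\mathcal R^\infty$ gives $k_VFk_V^{-1}=\psi_VF$, with the highest eigenvalue $\psi_V$ expanded at $x=0$.

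The *weight function* $E_V$ is a $V$-valued series in $\mathcal A^+$. Put $E_\xi=\langle\xi,E_V\rangle$ for $\xi\in V^*$. Isomorphisms that preserve highest vectors preserve $E_V$. The identities for $\mathcal R$ give
$$E_{V\otimes V'}=E_{V'}*\psi_{V'}E_V,\qquad E_{V(SP)}(Sp)=\sigma E_{V(P)}(p).\tag{4.1}$$

**Lemma 4.1.** *(a) For $F\in\mathcal A^+$ we have $\Delta F=\sum F'\otimes F''$, where $F''\in\mathcal A^+$ has loop degree at most that of $F$. Moreover,*
$$E_\xi*\psi F=\sum F''*E_{\xi F'}.\tag{4.2}$$
*(b) Every $\xi\in V^*$ equals $\langle0|F$ for some $F\in\mathcal A^+$, and then*
$$E_\xi\in\psi F+\mathcal A^+_>*\psi\mathcal A^+.\tag{4.3}$$
*In particular, $E_\xi$ is rational.*

*Proof.* (a) The Drinfeld generator $h_{j,1}$ satisfies $[h_{j,1},e_{j,r}]=(v_j+v_j^{-1})e_{j,r+1}$, in a suitable normalization. It is a polynomial in the Chevalley generators $e$, linear in the affine one $e_0$. By [Da], every term of $\Delta h_{j,1}$ other than $h_{j,1}\otimes1$ and $1\otimes h_{j,1}$ has a first leg of negative weight. That leg must contain $e_0$, so the second leg lies in $\mathcal A^+$.

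Hence $\Delta h_{j,1}\in1\otimes h_{j,1}+U\otimes\mathcal A^+$, and induction on $r$ gives $\Delta e_{j,r}\in U\otimes\mathcal A^+$. Both legs have non-negative loop degree, which gives the bound.

Now apply $\mathcal R\Delta(F)=\Delta^{\rm op}(F)\mathcal R$ to $1\otimes|0\rangle$. Since $\mathcal A^+_>$ kills $|0\rangle$, the left side is $E_Vk_VF$. This gives (4.2).

(b) Since $V$ is simple, $V^*=\langle0|\mathcal A$. On the span of the $e_{j,r}$ in $\operatorname{End}V$, the operator $\operatorname{ad}h_{j,1}$ is surjective, hence invertible. It preserves the span of the modes with $r\ge0$, so its inverse does too. Therefore $\mathcal A$ and $\mathcal A^+$ have the same image in $\operatorname{End}V$.

Equation (4.2) for the covector $\langle0|$ reads
$$\psi F=E_{\langle0|F}+\sum_{F''\in\mathcal A^+_>}F''*E_{\langle0|F'}.$$
The covectors in the sum have smaller depth, so (4.3) follows by induction. $\square$

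By (4.3), each term of the shuffle expansion of $\Omega E_\xi$ lies in some $\mathcal O\Phi_\prec$, and hence in $M$. The same holds for the terms of all shuffle products below. This allows us to shift the terms one at a time.

### 4.2 Difference equations

**Proposition 4.2.** *For every contour, $\Psi(P)=\int\Omega E_V$ solves (2.4).*

*Proof.* Let $V'$ be the product of the factors other than $V(P_\ell)$. Let $\psi'$ and $\psi_\ell$ be the highest eigenvalues of $V'$ and $V(P_\ell)$. Applying the first identity of (3.2) at $T_\ell P$, and then the second, gives
$$S_B\big((T_\ell\Omega)\,\zeta(A,B)\,\psi'(B)\big)=z^B\,\Omega\,\zeta(B,A)\,\psi_\ell(A).$$
By (4.1),
$$(T_\ell\Omega)\,E_{V(SP_\ell)\otimes V'}=\sum_{A\sqcup B}(T_\ell\Omega)\,\zeta(A,B)\,\psi'(B)\,E_{V'}(A)\,E_{V(SP_\ell)}(B).$$
Apply $S_B$ to the term indexed by $B$, and use (4.1) again. We obtain
$$(T_\ell\Omega)\,E_{V(SP_\ell)\otimes V'}\equiv(z\sigma)_\ell\,\Omega\,\big(E_{V(P_\ell)}*\psi_\ell E_{V'}\big)=(z\sigma)_\ell\,\Omega\,E_{V'\otimes V(P_\ell)}.\tag{4.4}$$

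Now start from $\Psi(P)$. The matrices $R_{\ell n}\cdots R_{\ell,\ell+1}$ move the $\ell$-th factor to the last place. By (4.4), the operator $(z\sigma)_\ell$ shifts it and moves it to the first place. The matrices $R_{\ell,\ell-1}\cdots R_{\ell1}$ return it to place $\ell$. This is (2.4). $\square$

## 5 The match of conformal blocks

Let $H$ be the image in $M/\nabla M$ of the symmetric elements of $M$. Write $[F]$ for the class of $\Omega F$.

**Theorem 3.** *The map $V_d^*\to H$, $\xi\mapsto[E_\xi]$, is an isomorphism of $K$-vector spaces.*

### 5.1 Spanning

**5.1.1.** Since $\Phi$ generates $M$, we have $M=\mathcal O\Phi+\nabla M$. The symmetrization of a monomial multiple of $\Phi$ on one torus is $\Omega$ times a shuffle product of generators. Hence the classes $[F]$, $F\in\mathcal A$, span $H$. Let $H^+$ be the span of those with $F\in\mathcal A^+$.

**5.1.2.** We show first that $H^+$ lies in the span of the $[E_\xi]$. Let $F\in\mathcal A^+_>$ be homogeneous, with $d'_i$ generators of type $i$, and put $z^F=\prod z_i^{d'_i}$. Shifting each term by (3.2) gives $[E_\xi*\psi\,\varpi F]=z^F[F*E_\xi]$. Together with (4.2), this yields
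$$[F*E_\xi]=z^{-F}\sum\big[(\varpi F)''*E_{\xi(\varpi F)'}\big].\tag{5.1}$$

Fix a bound on the loop degree. Let $Y$ be the span of those $F\otimes\xi\in\mathcal A^+\otimes V^*$ that have total depth $d$ and respect the bound. It is finite-dimensional. Put $\pi(F\otimes\xi)=[F*E_\xi]$.

Define an operator $\Theta$ on $Y$ by the right side of (5.1) when $F\in\mathcal A^+_>$, and by zero on $1\otimes V_d^*$. It preserves $Y$ by Lemma 4.1(a). Its matrix entries are polynomials in the $z_i^{-1}$ without constant term, so $1-\Theta$ is invertible over $K$. By (5.1),
$$\pi(Y)=\pi\big((1-\Theta)Y\big)\subset\pi(1\otimes V_d^*).$$
Since $E_{\langle0|}=1$ and the bound was arbitrary, the claim follows. In particular, $\dim H^+<\infty$.

**5.1.3.** To handle the negative modes, define
$$\Lambda\big(g(x;z)\,\Omega\big)=x_1\cdots x_k\;g(x;qz)\,\Omega$$
for rational $g$. This is a bijection of $\mathcal L$, semilinear for the automorphism $z\mapsto qz$ of $K$. By (3.3), it commutes with the shifts. It also commutes with permutations and normalizes $\mathcal O$. Hence it preserves $M$ and acts bijectively on $H$.

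On a product of generators, $\Lambda$ raises each mode by one, so $\Lambda H^+\subset H^+$. A semilinear bijection preserves dimension, so $\Lambda H^+=H^+$. Every $[F]$ is carried into $H^+$ by a power of $\Lambda$. Therefore $H=H^+$, and the $[E_\xi]$ span $H$.

### 5.2 Linear independence

**5.2.1.** Let $y\in X$ have all its coordinates in $\bigcup_\ell a_\ell v^{\mathbb Z}$. Let $\operatorname{Res}_y$ denote the successive residues at $x_k=y_k$, then $x_{k-1}=y_{k-1}$, and so on, against $\prod dx_\alpha/x_\alpha$.

All our functions have poles only on divisors $x_\alpha=cx_\beta$ and $x_\alpha=ca_\ell$. The following vanishing rule is immediate from the order of the residues.

$(*)$ *If, for some $\alpha$, no polar divisor through $y$ links $x_\alpha$ to a later variable or to a marked point, then $\operatorname{Res}_y$ vanishes.*

For a Laurent monomial $g$, define the Jackson sum
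$$\int h=\sum_{\lambda\in\mathbb Z^k}\operatorname{Res}_y\big(g\,(S^\lambda h)/\Phi\big).\tag{5.2}$$
The function $\Phi$ is regular and nonzero at $y$. The poles of $\Phi_\prec$ lie on divisors $q^rx_\alpha=v^{-b}x_\beta$ with $\alpha<\beta$, and $q^rx_\alpha=v^{-b}a_\ell$, always with $r\ge0$.

Let $h\in\mathcal O\Phi_\prec$. If $\lambda$ has a positive entry, then $(*)$ applies to the last $\alpha$ with $\lambda_\alpha>0$. So only $\lambda\le0$ contribute. If $h/\Phi$ is independent of $z$, the term indexed by $\lambda$ is proportional to $\prod z_{i_\alpha}^{\lambda_\alpha}$.

Since $M$ is spanned by shifts of $\mathcal O\Phi$, formula (5.2) defines a contour. Its values lie in the completion of $K$ with respect to total degree in the $z_i^{-1}$. For $\xi$ independent of $z$,
$$\int\Omega E_\xi=\operatorname{Res}_y\frac{g\,E_\xi}{\prod_{\alpha<\beta}\zeta(p_\alpha,p_\beta)}+O(z^{-1}).$$
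We have such contours for every numbering of the particles. It suffices to show that their leading terms cannot all vanish when $\xi\ne0$. The matrix of pairings then has a maximal minor with nonzero constant term.

**5.2.2.** Let $\oint$ be the normalized integral over the product of the oriented boundaries of the annuli $r_\alpha^{-1}<|x_\alpha|<r_\alpha$, where $r_1\gg\dots\gg r_k\gg1$. For $F\in\mathcal A$ and $p_\alpha=(j_\alpha,x_\alpha)$, we claim that
$$\langle0|F\,f_{j_1,n_1}\cdots f_{j_k,n_k}|0\rangle=\prod_\alpha\frac1{v_{j_\alpha}-v_{j_\alpha}^{-1}}\oint\frac{x_1^{n_1}\cdots x_k^{n_k}\;\psi F}{\prod_{\alpha<\beta}\zeta(p_\alpha,p_\beta)}\prod_\alpha\frac{dx_\alpha}{x_\alpha}.\tag{5.3}$$

To prove this, take $F$ to be a product of generators. Move $f_{j_1}(x_1)$ to the left until it kills $\langle0|$. By (2.2), each commutator removes one generator $e_{j_1,r}$ and inserts $x_1^r(\psi^+_{j_1}-\psi^-_{j_1})/(v_{j_1}-v_{j_1}^{-1})$. Moving $\psi^\pm_{j_1}$ to $\langle0|$ produces $\psi(p_1)$, and a factor $s(p_1,p')$ for each generator passed. These are expanded at $x_1=\infty$ for $\psi^+$ and at $x_1=0$ for $\psi^-$.

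Repeat with $x_2,\dots,x_k$. The result is a sum over matchings of the generators of $F$ with the variables. It has a factor $s(p_\alpha,p_\beta)$ whenever $\alpha<\beta$ and the generator matched with $\beta$ stands to the left of the one matched with $\alpha$. The shuffle expansion of $F/\prod\zeta$ is the same sum, which proves (5.3).

Integrating first in $x_k$, then in $x_{k-1}$, and so on, expresses $\oint$ as a finite sum of the operations $\operatorname{Res}_y$.

Now write $\xi=\langle0|F$ and use (4.3). In each shuffle term of an element of $\mathcal A^+_>*\psi\mathcal A^+$, some particle precedes all other particles and all marked points. After division by $\prod\zeta$, rule $(*)$ applies to that particle. So $E_\xi$ and $\psi F$ give the same leading terms.

If all leading terms vanish, then by (5.3) the covector $\xi$ kills every vector $f_{j_1,n_1}\cdots f_{j_k,n_k}|0\rangle$. These vectors span $V_d$, so $\xi=0$. This proves Theorem 3. $\square$

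### 5.3 Proof of Theorems 1 and 2(b)

By Lemma 3.3, $f\rho\Omega$ is a symmetric element of $M$. By Theorem 3, there is a unique $C_f\in V_d^*$, with entries in $K$, such that
$$f\rho\,\Omega\equiv\langle C_f,\Omega E_V\rangle.\tag{5.4}$$
After division by $\Omega$, this is an identity of rational functions. It therefore also holds at all shifted values of $a$. Applying any contour gives (1.2), where $\Psi$ is the solution of Proposition 4.2.

By Theorem 3, contours can take arbitrary values on a basis of the $[E_\xi]$. So $\Psi(P)$ can be any vector of $V_d$. Hence (2.4) is consistent, its solution space has dimension $\dim V_d$, and every solution comes from a contour. It follows that (1.2) maps the solutions onto the blocks.

Finally, $\rho\Omega$ generates $M$, so $M=\mathcal O\rho\Omega+\nabla M$. Symmetrizing shows that the classes $[f\rho]$ span $H$. Thus the $C_f$ span $V_d^*$, and (1.2) is injective.

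Case (F) is Theorem 1, and case (S) is Theorem 2(b). $\square$

## 6 Failure of the unfolded statement

### 6.1 A rank two example

Take $\mathfrak g=C_2$, so that $\tilde{\mathfrak g}=A_3$. Put one marked point at the short node, and take one screening charge of each type. Then $V_d$ has the basis $f_1f_2|0\rangle$, $f_3f_2|0\rangle$, which $\sigma$ permutes. So there are two independent blocks.

The corresponding space for $U_\hbar(\widehat{B_2})$ is the zero weight space of the vector representation, of dimension one. The second block arises because the poles in the long variable are spaced by $q$, and so form two orbits under $q^2$.

### 6.2 Proof of Theorem 2(a)

The failure already occurs for primary blocks. Let $\mathfrak g$ be non-simply-laced, and put $Q=q^m$. Take two marked points and one screening charge, all at the same long node, and put $u=a_1/a_2$.

The integrand (2.5) is then the $A_1$ integrand with base $Q$. By [AFO, §5.5], the blocks include, up to a common power of $u$, the two local solutions $F_1,F_2$ at $u=0$ of the equation for
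$${}_2\varphi_1(t,t\epsilon;Q\epsilon;Q,\hbar u).$$
Here $\epsilon$ is a generic parameter determined by $\mu$.

We show that $F_r=c(u)\langle C(u),\Psi_r(u)\rangle$, $r=1,2$, is impossible if $C$ is rational and the $\Psi_r$ solve the qKZ system of $U_\hbar(\widehat{{}^L\mathfrak g})$. We allow any meromorphic normalization factor $c$.

Call a $Q$-orbit in $\mathbb C^\times$ *odd* for a rational function if the orders of the function along the orbit have odd sum. Put
$$D_s=F_1(u)F_2(Q^su)-F_2(u)F_1(Q^su),\qquad s=1,2.$$
Both are nonzero, since $F_1$ and $F_2$ have generically different exponents at $u=0$. The hypergeometric equation shows that $D_2/D_1$ is rational and that
$$D_1(Qu)/D_1(u)=\text{const}\cdot\frac{1-\hbar u}{1-t^2\hbar u}.\tag{6.1}$$
This function has exactly two odd orbits.

On the electric side, the qKZ matrix is a constant matrix times $R_{12}$, on a two-dimensional weight space. On this space $R_{12}$ is the $\widehat{\mathfrak{sl}}_2$ $R$-matrix, with determinant $(u-v^2)/(v^2u-1)$. So the $m$-th iterate $A(u)$ of the qKZ matrix has a determinant with exactly $2m$ odd orbits, those of $v^{\pm2}q^{-r}$ for $0\le r<m$.

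Suppose that $F_r=c\langle C,\Psi_r\rangle$. Then
$$D_s=c(u)\,c(Q^su)\,g_s(u)\det(\Psi_1,\Psi_2)$$
for some nonzero rational functions $g_s$. Since $D_2/D_1$ is rational, so is $\kappa(u)=c(Qu)/c(u)$. Therefore
$$\frac{D_1(Qu)}{D_1(u)}=\kappa(u)\,\kappa(Qu)\,\frac{g_1(Qu)}{g_1(u)}\,\det A(u).$$
The factors in front of $\det A$ have even total order along every orbit. Comparing with (6.1) gives $2=2m$, a contradiction. The count is unaffected by rescaling $u$, or by replacing $v$ with another generic value. $\square$

## 7 Two limits

### 7.1 The critical limit

Frenkel, Hernandez and Reshetikhin expected the missing system to produce their folded Bethe equations at $q=1$. The system (2.4) does so. In case (F), formula (3.3) shows that the conditions $S_\alpha^{m_i}\Omega/\Omega=1$, with $i=i_\alpha$, become
$$z_i^{m_i}=\prod_{i_\ell=i}\frac{vx_\alpha-a_\ell}{x_\alpha-va_\ell}\prod_{\substack{\beta\ne\alpha\\ i_\beta=i}}\frac{x_\alpha-v^2x_\beta}{v^2x_\alpha-x_\beta}\prod_{i_\beta\sim i}\left(\frac{vx_\alpha-x_\beta}{x_\alpha-vx_\beta}\right)^{m_i/\min(m_i,m_{i_\beta})}.\tag{7.1}$$
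Here $\sim$ denotes adjacency. The exponents are minus the entries of the Cartan matrix of $\mathfrak g$, and these are the folded Bethe equations of [FHR].

Take a solution of (7.1) with $x_\alpha/x_\beta\notin\{1,v^{\pm1},v^{\pm2}\}$ for $\alpha\ne\beta$, and $x_\alpha/a_\ell\ne v^{\pm1}$. At $q=1$, shifts change only colors. By (7.1), formula (3.3) then defines $\Omega$, up to a constant, on the finite set of colorings of this solution. Summation over this set is shift-invariant.

The proof of Proposition 4.2 consists of rational identities that specialize to $q=1$. So the vector $\sum_{\text{colorings}}\Omega E_V$, if nonzero, is a common eigenvector of the $m_{i_\ell}$-th iterates of the operators in (2.4). By (3.2), its eigenvalues are $\prod_{i_\alpha=i_\ell}(vx_\alpha-a_\ell)/(x_\alpha-va_\ell)$. We do not prove the conjectures of [FHR] on the full family of folded Hamiltonians.

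### 7.2 The conformal limit

This remark is a formal computation, and nothing above depends on it. Let $q\to1$ with $q=\hbar^{-{}^L(k+h^\vee)}$ and $\eta$ fixed, where ${}^L(k+h^\vee)$ is the shifted level of [AFO].

To first order, the $m$-th iterate of (2.4) contains the classical $r$-matrix of $\tilde{\mathfrak g}$, averaged over $\sigma$ in one leg. This average is the $r$-matrix of $\tilde{\mathfrak g}^\sigma={}^L\mathfrak g$. So the folded system tends to the trigonometric KZ system of ${}^L\mathfrak g$, acting on the restriction of $V$. Writing $t=q^\beta$, we get
$$\beta=Nm+\frac1{{}^L(k+h^\vee)}.$$
For $N=1$, this is the relation between the two chiral algebras predicted in [AFO].
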